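\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[a4paper,vmargin={2cm,3cm},includehead]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CM}{\mathcal M}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
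\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\veps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Ergodic averages without seminorm control]{Ergodic averages along arithmetic progressions without seminorm control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an integer sequence that equidistributes the orbits of all ergodic $\ell$-step nilsystems can replace $n$ in the ergodic averages along $\ell$-term arithmetic progressions, in every system, without changing the mean limit. This proves a conjecture of Frantzikinakis, Johnson, Lesigne and Wierdl, which Frantzikinakis and Kuca had established for sequences that are good for seminorm control. We also show that sequences that are jointly equidistributed on the circle are jointly ergodic, answering a question of Frantzikinakis. Both results follow from one theorem: if the iterates and their differences are equidistributed on the circle, then the maximal distal factor is characteristic. Its proof uses sated extensions to turn a hypothetical correlation into an exact relation between characters, and unit equations to rule this relation out.
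\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Furstenberg's proof of Szemer\'edi's theorem \cite{Fu77} is based on the averages
\begin{equation}\label{E:linear}
\frac1N\sum_{n=1}^N T^{k_1n}f_1\cdots T^{k_\ell n}f_\ell,
\end{equation}
where $(X,\mu,T)$ is a system,\footnote{A \emph{system} is an invertible measure preserving transformation of a standard probability space.} $f_1,\dots,f_\ell\in L^\infty(\mu)$ and $k_1,\dots,k_\ell\in\Z$. Host and Kra \cite{HK05} and Ziegler \cite{Zie07} proved that they converge in $L^2(\mu)$ and that the limit is governed by nilsystems. To find progressions whose difference is a term of a given sequence $a\colon\N\to\Z$, one would like to know that
\begin{equation}\label{E:AP}
\frac1N\sum_{n=1}^N T^{k_1a(n)}f_1\cdots T^{k_\ell a(n)}f_\ell
\end{equation}
has the same limit. When $\ell=1$, the spectral theorem shows that it is enough to test this on rotations. No such tool is available for larger $\ell$.

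\begin{question}\label{Q:AP}
Suppose that \eqref{E:linear} and \eqref{E:AP} have the same limit in all $\ell$-step nilsystems. Do they have the same limit in all systems?
\end{question}

There is a parallel question about the averages
\begin{equation}\label{E:general}
\frac1N\sum_{n=1}^N T^{a_1(n)}f_1\cdots T^{a_\ell(n)}f_\ell .
\end{equation}

\begin{question}\label{Q:JE}
Suppose that \eqref{E:general} converges to the product of the integrals for all ergodic rotations. Does it do so for all ergodic systems?
\end{question}

A positive answer to Question~\ref{Q:AP} was conjectured by Frantzikinakis, Johnson, Lesigne and Wierdl \cite{FJLW10}; we use the formulation in \cite[Conjecture~1]{FK24}. Question~\ref{Q:JE} is \cite[Problem~1]{Fr23}. The best previous results are \cite[Theorem~3.1]{FK24} and \cite[Theorem~1.1]{Fr23}. They develop the degree lowering method of Peluse and Prendiville \cite{Pe19,PP24}, and give positive answers provided that the averages are already known to be controlled by some Gowers--Host--Kra seminorm. Such control is normally obtained from van der Corput's inequality, which requires algebraic or analytic information about the sequences.

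Related work has shown that the analogy with the spectral theorem has limits. Bri\"et and Green \cite{BG22} found correlation sequences that are not approximate integral combinations of nilsequences. Alweiss \cite{Al25} (see also \cite{Gr26}) found a set of nil-Bohr recurrence that is not a set of double recurrence. Shalom disproved two other conjectures of \cite{FK24} in \cite{Sh26a}, and described the correlation sequences of nilsystems in \cite{Sh26b}. On the positive side, the solution of Rokhlin's multiple mixing problem in the preprint \cite{O26a} settles both questions for mixing systems. To our knowledge they have remained open for weakly mixing systems, even when $\ell=2$.

In this paper we answer both questions positively, for every $\ell$ and with no further hypothesis. The main step is Theorem~\ref{T:distal}, which obtains a characteristic factor from equidistribution on the circle alone.

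\section{Definitions of the good properties}

We write $e(t):=e^{2\pi it}$, $\T:=\mathbb R/\Z$ and $[N]:=\{1,\dots,N\}$, and $\E_{n\in[N]}$ denotes the average over $[N]$. The first two definitions follow \cite{FK24} and \cite{Fr23}.

\begin{definition}[Good properties along APs]
A sequence $a\colon\N\to\Z$ is
\begin{enumerate}
\item \emph{good for mean convergence along $\ell$-term APs} for a system if \eqref{E:AP} converges in $L^2(\mu)$ to the limit of \eqref{E:linear}, for all $k_i\in\Z$ and $f_i\in L^\infty(\mu)$;
\item \emph{good for $\ell$-step equidistribution} if $(b^{a(n)}\Gamma)$ is equidistributed in $G/\Gamma$ whenever $b\in G$ acts ergodically on a nilmanifold $G/\Gamma$ of step at most $\ell$.
\end{enumerate}
\end{definition}

Property (ii), applied to rotations, gives $\E_{n\in[N]}\,e(a(n)t)\to0$ for all non-zero $t\in\T$.

\begin{definition}[Good properties of several sequences]
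The sequences $a_1,\dots,a_\ell\colon\N\to\Z$ are
\begin{enumerate}
\item \emph{jointly ergodic} if \eqref{E:general} converges in $L^2(\mu)$ to $\prod_i\int f_i\,d\mu$ for all ergodic systems and all $f_i\in L^\infty(\mu)$;
\item \emph{good for equidistribution} if $\E_{n\in[N]}\,e(a_1(n)t_1+\dots+a_\ell(n)t_\ell)\to0$ for all non-zero $(t_1,\dots,t_\ell)\in\T^\ell$.
\end{enumerate}
\end{definition}

Our key result needs much less.

\begin{definition}[Pairwise equidistribution]
Let $I$ be a finite set. A sequence $(\nu_N)$ of probability measures on $\Z^I$ is \emph{pairwise equidistributed} if there is a finite set $\Theta\subset\T$ such that
\[
\lim_{N\to\infty}\E_{\bn\sim\nu_N}\,e((n_i-n_j)t)=0\qquad\text{for all } i\ne j \text{ and } t\notin\Theta.
\]
The sequences $a_1,\dots,a_\ell$ are \emph{pairwise equidistributed} if this holds for the laws of the vector $(0,a_1(n),\dots,a_\ell(n))$, with $n$ uniform in $[N]$.
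\end{definition}

\section{Main results}

\subsection{Mean convergence along arithmetic progressions}

\begin{theorem}[Criterion for convergence along APs]\label{T:AP}
For every $\ell\in\N$ and $a\colon\N\to\Z$ the following are equivalent:
\begin{enumerate}
\item $a$ is good for mean convergence along $\ell$-term APs for all systems.
\item $a$ is good for mean convergence along $\ell$-term APs for all $\ell$-step nilsystems.
\item $a$ is good for $\ell$-step equidistribution.
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ The new implication is (iii)$\implies$(i). It shows that the seminorm hypothesis of \cite[Theorem~3.1]{FK24} is a consequence of (iii).

$\bullet$ The step $\ell$ cannot be lowered, by an example given after \cite[Theorem~3.1]{FK24}.
\end{remarks}

Furstenberg's multiple recurrence theorem and correspondence principle now give the following.

\begin{corollary}
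If $a$ is good for $\ell$-step equidistribution and $k_1,\dots,k_\ell\in\Z$, then every set of integers of positive upper density contains $m,\,m+k_1a(n),\dots,m+k_\ell a(n)$ for some $m\in\Z$ and $n\in\N$.
\end{corollary}

\subsection{Joint ergodicity}

\begin{theorem}[Criterion for joint ergodicity]\label{T:JE}
The sequences $a_1,\dots,a_\ell\colon\N\to\Z$ are jointly ergodic if and only if they are good for equidistribution.
\end{theorem}

\subsection{Key result on characteristic factors}

\begin{theorem}[The distal factor is characteristic]\label{T:distal}
Let $a_1,\dots,a_\ell$ be pairwise equidistributed, and let $W$ be the maximal distal factor of an ergodic system. If $f_1,\dots,f_\ell\in L^\infty(\mu)$ and $\E(f_j|W)=0$ for some $j$, then \eqref{E:general} converges to $0$ in $L^2(\mu)$. In particular, for weakly mixing systems \eqref{E:general} always converges to the product of the integrals.
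\end{theorem}

The squared norm of \eqref{E:general} is an average of correlations of order $2\ell$, taken over the law of
\begin{equation}\label{E:doubled}
(a_1(n),\dots,a_\ell(n),a_1(n'),\dots,a_\ell(n')),\qquad n,n'\text{ independent and uniform in }[N].
\end{equation}
These laws are pairwise equidistributed if $a_1,\dots,a_\ell$ are. So Theorem~\ref{T:distal} is a special case of the next statement, which is better suited to induction.

\begin{theorem}\label{T:key}
Let $(\nu_N)$ be pairwise equidistributed on $\Z^I$ and let $X\to W$ be a relatively weakly mixing extension of ergodic systems. If $f_i\in L^\infty(\mu)$ for $i\in I$, and $\E(f_j|W)=0$ for some $j$, then
\[
\lim_{N\to\infty}\E_{\bn\sim\nu_N}\int\prod_{i\in I}T^{n_i}f_i\,d\mu=0 .
\]
\end{theorem}

A counterexample with $r=|I|$ minimal gives a joining that is $(r-1)$-wise independent over the base but not independent. Whether such joinings exist for weakly mixing systems of zero entropy is a well known question of del Junco and Rudolph \cite{dJR87}; see \cite{Ho91} for singular spectrum. We do not answer it. We use instead that our joining is defined on all systems at once. In a sated extension it commutes with other joinings, and in particular with itself. This produces commuting symmetries of the fibres, whose eigenfunctions behave like characters of a compact abelian group (Section~\ref{S:characters}). The correlation then becomes an exact linear relation between characters, and finally a unit equation in a field (Section~\ref{S:algebra}).

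Several ingredients have earlier sources. Sated extensions are due to Austin \cite{Au10,Au15}. The preprint \cite{O26b} combines them with square arrays of iterated joinings and with minimal correlations, in order to prove pointwise convergence for mixing systems; we use no results from \cite{O26a,O26b}. Our tightness argument for cocycles is in the spirit of Moore and Schmidt \cite{MS80}. Unit equations were applied to multiple mixing of algebraic actions by Schmidt and Ward \cite{SW93} and Masser \cite{Ma04}, and the use of derivations in positive characteristic is taken from that circle of ideas. Proposition~\ref{P:lift} is a form of Furstenberg's unique ergodicity argument for group extensions \cite{Fu61}.

\subsection{Further directions}
We need the set $\Theta$ to be finite, in order to get the bounded density in Lemma~\ref{L:basic}(ii). So we do not cover sequences that are only good for irrational equidistribution. In particular, the seminorm hypothesis remains in \cite[Theorems~3.2 and~3.4]{FK24}, and the recurrence conjecture of Frantzikinakis, Lesigne and Wierdl \cite{FLW09} is not settled here. We also do not treat commuting transformations.

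\section{Basic notation and background}

\subsection{Basic notation}
All transformations are called $T$, they act diagonally on products, and $T^nf:=f\circ T^n$. A point of a system and its image in a factor are denoted by the corresponding letters, such as $x\in X$ and $w\in W$. The measure on $W$ is $\mu_W$, and $\mu_w$ is the law of $x$ given $w$. We write $T_*\colon L^2(\mu_w)\to L^2(\mu_{Tw})$ for the map $f\mapsto f\circ T^{-1}$. A family of objects attached to the fibres is \emph{equivariant} if it is preserved by $T_*$.

All families are measurable and defined almost everywhere. Our Hilbert spaces are separable and our groups of characters are countable, so an identity between operators or homomorphisms holds almost surely once it does so on each member of a suitable countable set of sections.

\subsection{Relative weak mixing}
An extension $X\to W$ of ergodic systems is \emph{relatively weakly mixing} (rwm) if the relatively independent product $X\times_WX$ is ergodic. It is \emph{distal} if it is built by a countable transfinite tower of isometric extensions and inverse limits. We use the following facts about ergodic systems \cite{Fu77,Zim76,Gl03}.

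\begin{itemize}
\item[(W1)] If $X\to W$ is rwm and $\Omega\to W$ is ergodic, then $X\times_W\Omega$ is ergodic and rwm over $\Omega$. All eigenfunctions of $X$ are $W$-measurable.
\item[(W2)] Relatively independent products, intermediate factors and inverse limits of rwm extensions of $W$ are rwm over $W$.
\item[(W3)] Every extension $Y\to W$ has an intermediate factor $W^+$ with $Y\to W^+$ rwm and $W^+\to W$ distal.
\item[(W4)] Two factors of a system that contain $W$, one rwm and the other distal over $W$, are conditionally independent given $W$.
\end{itemize}

\subsection{Host--Kra factors and nilsystems}
For an ergodic system, let $\nnorm{\cdot}_s$ be the seminorms and $Z_s$ the factors of \cite{HK05}. Thus $\nnorm f_{s+1}^{2^{s+1}}=\lim_H\E_{h\in[H]}\nnorm{\overline f\cdot T^hf}_s^{2^s}$, and $\nnorm f_{s+1}=0$ if and only if $\E(f|Z_s)=0$. The factor $Z_s$ is an inverse limit of ergodic nilsystems. For distinct non-zero $k_i$ and $1$-bounded $f_i$, the limit $L(f_1,\dots,f_\ell)$ of \eqref{E:linear} satisfies
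\begin{equation}\label{E:HK}
\norm{L(f_1,\dots,f_\ell)}_{L^2(\mu)}\le C\min_j\nnorm{f_j}_{\ell+1},
\end{equation}
where $C$ depends only on the $k_i$ \cite{HK05,Lei05}. Degree lowering enters our proof through the following result.

\begin{theorem}[{\cite[Theorem~3.3]{FK24}}]\label{T:FK}
Properties (ii) and (iii) of Theorem~\ref{T:AP} are equivalent. They imply that $a$ is good for mean convergence along $\ell$-term APs for all nilsystems, of any step.
\end{theorem}

\subsection{Unit equations}

\begin{theorem}[\cite{ESS02}]\label{T:ESS}
Let $\K$ be a field of characteristic $0$ and $C\subset\K^\times$ a finitely generated group. The equation $x_1+\dots+x_s=-1$ has only finitely many solutions in $C$ for which no non-empty subsum of the left side vanishes.
\end{theorem}

We also use two standard facts about a finitely generated field $\K$ of characteristic $p>0$. First, the elements of $\K^\times$ that have a positive power in a given finitely generated subgroup form a finitely generated group. Second, $\K^p$ is the common kernel of finitely many derivations of $\K$.

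\section{Preliminary results for the proof of Theorem~\ref{T:key}}

Fix $I=[r]$ and a pairwise equidistributed sequence $(\nu_N)$ with exceptional set $\Theta$.

\subsection{Limit joinings}
For a system $Y$, let $\CJ(Y)$ be the set of $T$-invariant measures on $Y^I$ with all marginals $\mu_Y$. It is compact and metrizable in the topology of convergence on products $\bigotimes_if_i$ of bounded functions. Put $T^\bn y:=(T^{n_i}y)_{i\in I}$, and let $\lambda_Y^\bn\in\CJ(Y)$ be its law. A \emph{limit joining} $\lambda_Y$ is a limit of $\E_{\bn\sim\nu_N}\lambda_Y^\bn$ along a subsequence.

We pass to subsequences freely. Limit joinings that appear together are taken along a common subsequence, so they are compatible with factor maps. We write $\by=(y_i)_{i\in I}$ for a random point with law $\lambda_Y$, and $y_J:=(y_j)_{j\in J}$.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item If $X$ is a factor of $Y$, then $y_i$ and $\bx$ are conditionally independent given $x_i$.
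\item If $Y$ is ergodic and $i\ne j$, then the law of $(y_i,y_j)$ has a density with respect to $\mu_Y\times\mu_Y$ of the form $\sum_tz_t\,\overline{e_t}\otimes e_t$. Here $t$ runs over the $t\in\Theta$ for which $e(t)$ is an eigenvalue, and $e_t$ is a corresponding eigenfunction of modulus one.
\end{enumerate}
\end{lemma}

\begin{proof}
If the $g_j$ are $X$-measurable, then in $\int T^{n_i}f\cdot\prod_jT^{n_j}g_j$ we may replace $f$ by $\E(f|X)$. This gives (i). By the spectral theorem, along a subsequence $\E_{\bn\sim\nu_N}T^{n_i-n_j}$ converges strongly to a linear combination of the projections on the eigenspaces with $t\in\Theta$. This gives (ii).
\end{proof}

Theorem~\ref{T:key} is trivial for $r=1$, and for $r=2$ it follows from Lemma~\ref{L:basic}(ii) and (W1). \emph{Until the end of Section~\ref{S:algebra} we assume that $r\ge3$ and that Theorem~\ref{T:key} holds for smaller index sets.}

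A \emph{pair} is an rwm extension $X\to W$ of ergodic systems, together with a subsequence along which $\lambda_X$ exists.

\begin{lemma}[Independence of proper subsets]\label{L:indep}
Let $X\to W$ be a pair and $J\subsetneq I$. The law of $x_J$ given the whole of $\bw$ is $\bigotimes_{j\in J}\mu_{w_j}$.
\end{lemma}

\begin{proof}
Let $G=\prod_{j\in J}f_j(x_j)$, where the $f_j$ are bounded and one of them has $\E(f_j|W)=0$. It suffices to show that $G$ is orthogonal to every $F(\bw)\in L^2(\lambda_W)$. A limit joining of the $k$-fold relative power of $X$ over $W$ contains $k$ copies of $G$, each with the same inner product with $F$. Since $\E(f_j\otimes\overline{f_j}|W)=0$, the induction hypothesis for $J$ shows that the copies are pairwise orthogonal. Bessel's inequality gives $k|\langle G,F\rangle|^2\le\norm G_2^2\norm F_2^2$. Let $k\to\infty$.
\end{proof}

\subsection{Sated pairs}
An \emph{enlargement} of a pair $X\to W$ is a pair $Y\to\Omega$ with compatible factor maps $Y\to X$ and $\Omega\to W$, such that the law of $x$ given $\omega$ is $\mu_w$. We require its subsequence to be eventually contained in that of $X\to W$. An enlargement of an enlargement is an enlargement. By (W1), every ergodic extension $\Omega\to W$ gives an enlargement $X\times_W\Omega\to\Omega$.

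\begin{definition}
A pair is \emph{sated} if $e(t)$ is an eigenvalue of $W$ for all $t\in\Theta$, and
\begin{equation}\label{E:sated}
\E(F\mid\omega_J,y_K)=\E(F\mid w_J,x_K)
\end{equation}
for every enlargement $Y\to\Omega$, every $F\in L^2(\lambda_X)$ and all $J,K\subset I$.
\end{definition}

\begin{lemma}\label{L:sated}
Every pair has a sated enlargement.
\end{lemma}

\begin{proof}
First add the required eigenvalues, by taking an ergodic joining of $W$ with a rotation. For fixed $(F,J,K)$, the \emph{energy} $\norm{\E(F\mid\omega_J,y_K)}_2$ is at most $\norm F_2$ and does not decrease under enlargement. Construct successive enlargements $X_m\to W_m$. At step $m$, treat one triple $(F,J,K)$, and choose the enlargement so that its energy is within $1/m$ of the supremum over all enlargements of the previous pair. Arrange that for each $k$, each triple with $F$ in a countable dense subset of $L^2(\lambda_{X_k})$ is treated infinitely often.

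Let $X_\infty\to W_\infty$ be the inverse limit, with the diagonal subsequence. It is the inverse limit of the extensions $X_m\times_{W_m}W_\infty\to W_\infty$, so it is rwm and it enlarges every stage. Any enlargement of it also enlarges every stage, and so does not increase any of the treated energies. Equal energies for nested $\sigma$-algebras give equal conditional expectations. Thus \eqref{E:sated} holds for a dense set of $F$, and hence for all $F$.
\end{proof}

Let $\lambda_\bw$ be the law of $\bx$ given $\bw$. For a sated pair and an enlargement $Y\to\Omega$ we have the following three properties.

\begin{itemize}
\item[(S1)] The law of $\bx$ given $\bom$ is $\lambda_\bw$.
\item[(S2)] $\E(f(x_i)\mid\bom,y_{I\setminus\{i\}})=\E(f(x_i)\mid\bw,x_{I\setminus\{i\}})$ for $f\in L^2(\mu)$.
\item[(S3)] Let $i\neq j$. Given $\bw$, the points $\omega_i,\omega_j$ are independent, and their laws are those of $\omega$ given $w=w_i$ and $w=w_j$.
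\end{itemize}

The first two are cases of \eqref{E:sated}. For (S3), the case $J=\{i,j\}$, $K=\emptyset$ says that $\bw$ and $(\omega_i,\omega_j)$ are independent given $(w_i,w_j)$. It remains to note that the density of $(\omega_i,\omega_j)$ in Lemma~\ref{L:basic}(ii) is a function of $(w_i,w_j)$, because $\Omega$ is ergodic and $W$ has all the eigenvalues involved. Note that (S3) applies to every ergodic extension $\Omega\to W$.

\section{Reduction to a bundle of characters}\label{S:characters}

Let $X\to W$ be a sated pair. For $f_i\in L^2(\mu_{w_i})$ put
\[
\tau_\bw(f_1,\dots,f_r):=\int\bigotimes_if_i\,d\lambda_\bw,\qquad
\Delta^i_\bw f_i:=\E_{\lambda_\bw}\big(f_i(x_i)\mid x_{I\setminus\{i\}}\big).
\]
By Lemma~\ref{L:indep}, $\Delta^i_\bw$ is a contraction from $L^2(\mu_{w_i})$ to $\bigotimes_{j\ne i}L^2(\mu_{w_j})$, and $\tau_\bw$ is a bounded multilinear form. Define the non-negative operators
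\[
P^i_\bw:=(\Delta^i_\bw)^*\Delta^i_\bw,\qquad \bar P_w:=\sum_{i\in I}\E(P^i_\bw\mid w_i=w).
\]
Let $H_w\subset L^2(\mu_w)$ be the closure of the range of $\bar P_w$. It contains the constants. Almost surely, $\tau_\bw$ vanishes as soon as one of its arguments $f_i$ is orthogonal to $H_{w_i}$. All operators in this section commute with complex conjugation. If $A$ is an operator, $A^{(j)}$ denotes its action in the $j$-th variable of a tensor or a multilinear form.

\subsection{Rigidity of links}
A \emph{link} is a pair $Y\to\Omega$ that enlarges $X\to W$ in two ways, through maps denoted $(x,w)$ and $(x',w')$. Given $\omega$, it couples $\mu_w$ with $\mu_{w'}$. Let
\[
M_\omega\colon L^2(\mu_w)\to L^2(\mu_{w'}),\qquad (M_\omega f)(x'):=\E(f(x)\mid x',\omega),
\]
be the Markov operator of this coupling. Exchanging the two maps replaces $M_\omega$ by $M_\omega^*$.

\begin{lemma}[Key identity]\label{L:identity}
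For every link, every $i\in I$ and $\lambda_\Omega$-almost every $\bom$,
\begin{equation}\label{E:identity}
\tau_{\bw'}\big(M_{\omega_i}f,\,(g_j)_{j\ne i}\big)=\tau_\bw\big(f,\,(M_{\omega_j}^*g_j)_{j\ne i}\big),
\end{equation}
where the first argument shown is in position $i$. Equivalently, $\Delta^i_{\bw'}M_{\omega_i}=(\bigotimes_{j\ne i}M_{\omega_j})\Delta^i_\bw$.
\end{lemma}

\begin{proof}
For $f,g_j\in L^\infty(\mu)$ we compute $\E\big(f(x_i)\prod_{j\ne i}g_j(x'_j)\mid\bom\big)$ in two ways. By Lemma~\ref{L:basic}(i), applied to the factor generated by $(\omega,x')$, we may replace $f(x_i)$ by $(M_{\omega_i}f)(x'_i)$. Then (S1) gives the left side of \eqref{E:identity}.

By (S2) we may instead replace $f(x_i)$ by $(\Delta^i_\bw f)(x_{I\setminus\{i\}})$. By Lemma~\ref{L:indep} for $Y\to\Omega$, the points $y_j$ with $j\ne i$ are independent given $\bom$, each with the law of $y$ given $\omega_j$. So we may replace each $g_j(x_j')$ by $(M^*_{\omega_j}g_j)(x_j)$, and we get the right side.
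\end{proof}

\begin{lemma}[Links are partial isometries]\label{L:rigid}
For every link there are closed subspaces $V_w,V'_w\subset H_w$, depending only on $w$, such that almost surely the following hold for all $i$.
\begin{enumerate}
\item $M_{\omega_i}P^i_\bw=P^i_{\bw'}M_{\omega_i}$.
\item $M_\omega$ maps $V_w$ unitarily onto $V'_{w'}$ and vanishes on $H_w\ominus V_w$.
\item $P^i_\bw V_{w_i}\subset V_{w_i}$. Moreover, if $M^*_{\omega_i}M_{\omega_i}f=f$, then $\Delta^i_\bw f\in\bigotimes_{j\ne i}V_{w_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:identity} to the reversed link and take adjoints. This gives
\[
M_{\omega_i}(\Delta^i_\bw)^*=(\Delta^i_{\bw'})^*\bigotimes_{j\ne i}M_{\omega_j}.
\]
Together with Lemma~\ref{L:identity} it proves (i). Now condition (i) on $\omega_i$, use Lemma~\ref{L:basic}(i), and sum over $i$. We get $M_\omega\bar P_w=\bar P_{w'}M_\omega$. So $M_\omega$ and $M^*_\omega$ map $H_w$ and $H_{w'}$ into each other.

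Put $Q_\omega:=M_\omega^*M_\omega$. For $J\subset I$, let $Q_J\tau$ be the form $\tau_\bw$ with $Q_{\omega_j}$ inserted in each position $j\in J$. Use \eqref{E:identity} for the reversed link in position $i$, and then for the link itself in a position $k\ne i$. This gives
\[
Q_{\{i\}}\tau(f_1,\dots,f_r)=\tau_{\bw'}(M_{\omega_1}f_1,\dots,M_{\omega_r}f_r)=Q_{I\setminus\{k\}}\tau(f_1,\dots,f_r).
\]
Since $r\ge3$, any two indices $i,j$ avoid some $k$. Hence
\begin{equation}\label{E:move}
Q_{\omega_i}^{(i)}\tau_\bw=Q_{\omega_j}^{(j)}\tau_\bw\qquad(i,j\in I).
\end{equation}
Operators in different positions commute. So we can use \eqref{E:move} to move all $r-1$ operators of $Q_{I\setminus\{k\}}\tau$ to position $i$, and we get $\Delta^i_\bw(Q_{\omega_i}-Q_{\omega_i}^{r-1})=0$. Therefore $(Q_{\omega_i}-Q_{\omega_i}^{r-1})P^i_\bw=0$, and averaging as before gives $(Q_\omega-Q_\omega^{r-1})\bar P_w=0$. As $0\le Q_\omega\le1$ and $r-1\ge2$, the operator $Q_\omega$ acts on $H_w$ as an orthogonal projection.

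By (S3), the two sides of \eqref{E:move} with $i\ne j$ are independent given $\bw$. So both are functions of $\bw$. If $\omega,\tilde\omega$ are independent samples over $w_i$, independent of $\bw$ given $w_i$, it follows that $(Q_\omega-Q_{\tilde\omega})P^i_\bw=0$. Averaging over $\bw$ shows that $Q_\omega|_{H_w}$ depends only on $w$. Let $V_w$ be its range, and define $V'_w$ from the reversed link. This proves (ii).

By (i) for the link and its reverse, $P^i_\bw$ commutes with $Q_{\omega_i}$, and its range lies in $H_{w_i}$. This gives the first part of (iii). For the second, $\Delta^i_\bw f$ lies in $\bigotimes_{j\ne i}H_{w_j}$, and by \eqref{E:move} it is fixed by each $Q^{(j)}_{\omega_j}$.
\end{proof}

\subsection{Links built from the limit joining}
We now regard $(X^I,\lambda_X)$ itself as a system. In this role we write its points as $(x^1,\dots,x^r)$, and their images in $W^I$ as $\bv=(v^1,\dots,v^r)$.

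\begin{lemma}\label{L:column}
Let $j\ne k$. For almost every ergodic component $\eta$ of $\lambda_X$, the system $Y=(X^I,\eta)$ has factors $Y\to\Omega\to W^*$ with the following properties.
\begin{enumerate}
\item $\bv$ is $W^*$-measurable, and $x^l$ is $\Omega$-measurable for $l\ne j,k$.
\item $\Omega\to W^*$ is rwm, and $x^j,x^k$ are independent given $W^*$.
\item $Y\to\Omega$ is a link, with $(x,w)=(x^j,v^j)$ and $(x',w')=(x^k,v^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\subsetneq I$. By Lemma~\ref{L:indep}, the factor generated by $\bv$ and $(x^l)_{l\in J}$ is the extension of $\lambda_W$ with fibres $\bigotimes_{l\in J}\mu_{v^l}$. By (W1) and (W2), it is ergodic and rwm over almost every ergodic component of $\lambda_W$. So for almost every $\eta$, the law of $(x^l)_{l\in J}$ given $\bv$ is still this product.

Let $W^*$ be given by (W3) over the factor generated by $\bv$. By (W4), the same product law holds given $W^*$. Let $\Omega_0$ be generated by $W^*$ and the $x^l$ with $l\ne j,k$, and let $\Omega$ be given by (W3) over $\Omega_0$. The factor generated by $\Omega_0$ and $x^j$ is $X\times_W\Omega_0$. So by (W1) and (W4), the law of $x^j$ given $\Omega$ is $\mu_{v^j}$. The same holds for $x^k$. Finally, $\Omega\to W^*$ is rwm by (W2).
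\end{proof}

\subsection{Characters}

\begin{definition}
A \emph{character bundle} for a pair is an equivariant family of countable groups $\Gamma_w$ of functions of modulus one on $(X,\mu_w)$, taken modulo constant factors, in which every non-trivial element has integral $0$.
\end{definition}

We write these groups additively and call their elements \emph{characters}. Distinct characters are orthogonal. Their closed span is denoted $L^2(\Gamma_w)$.

\begin{proposition}\label{P:characters}
If Theorem~\ref{T:key} fails for $(\nu_N)$, then some sated pair has a character bundle such that
\begin{enumerate}
\item $\Delta^i_\bw L^2(\Gamma_{w_i})\subset\bigotimes_{j\ne i}L^2(\Gamma_{w_j})$ almost surely, for all $i$;
\item with positive probability, $\Delta^i_\bw$ does not vanish on some non-trivial character, for some $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: a non-trivial link.}
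After relabelling, we have a pair and bounded $f_l$ with $\E(f_1|W)=0$ and $\int\bigotimes_lf_l\,d\lambda_X\ne0$. Both properties survive enlargement, so we may assume that the pair is sated. They also survive if we replace $f_1$ by its fibrewise projection on $H_w$. Choose a component $\eta$ with $\int\bigotimes_lf_l\,d\eta\ne0$ to which Lemma~\ref{L:column} applies, with $(j,k)=(1,2)$. For this link, $M_\omega f_1\ne0$ with positive probability. So the spaces $V_w$ of Lemma~\ref{L:rigid} contain non-constant functions.

\textbf{Step 2: random symmetries of the fibres.}
Let $\CB_w$ and $\CB'_w$ be the $\sigma$-algebras generated by $V_w$ and $V'_w$. For $f\in V_w$ we have $\norm{M_\omega f}=\norm f$, so $f(x)=(M_\omega f)(x')$ almost surely given $\omega$. Hence $M_\omega$ restricts to an isomorphism of measure algebras $L^2(\CB_w)\to L^2(\CB'_{w'})$, with inverse $M_\omega^*$.

Given $w^*\in W^*$, take independent samples $\omega,\tilde\omega$ over $w^*$ and put $U:=M_{\tilde\omega}^*M_\omega$. This is a random automorphism of $\CB_w$ that preserves $V_w$. By Lemma~\ref{L:column}(ii), $\E(M_\omega|w^*)f=\int f\,d\mu_w$, and so $\E(U|w^*)f=\int f\,d\mu_w$. Thus only constants are fixed by almost every $U$.

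Call a non-zero $\chi\in L^2(\CB_w)$ an \emph{eigenfunction} if $U\chi\in\C\chi$ for almost every $U$. Then $|\chi|$ is constant. If $\int\chi\,d\mu_w\ne0$, then $\chi$ is fixed, and so it is constant. Products and conjugates of eigenfunctions are eigenfunctions. So the eigenfunctions modulo constants form a countable group $\Gamma_{w^*}$, whose non-trivial elements have integral $0$. The family is equivariant by construction, and the Lusin--Novikov theorem enumerates it by countably many measurable sections.

\textbf{Step 3: the eigenfunctions span $L^2(\CB_w)$.}
Fix $i\ne j$. Sample $\bom$ from $\lambda_\Omega$. Let $\tilde{\bom}$ be a conditionally independent copy given $\bw^*$ and all $\omega_l$ with $l\ne i,j$. Put $U_l:=M^*_{\tilde\omega_l}M_{\omega_l}$, which is the identity on $V_{w_l}$ for $l\ne i,j$. By Lemma~\ref{L:indep} for $\Omega\to W^*$, the law of $U_i$ given $\bw^*$ is that of $U$ given $w_i^*$. For $f_l\in V_{w_l}$, Lemma~\ref{L:identity} gives
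\[
\tau_{\bw'}(M_{\omega_1}f_1,\dots,M_{\omega_r}f_r)=\tau_\bw(f_1,\dots,f_r),
\]
and likewise for $\tilde\bom$. Hence $\tau_\bw(U_1f_1,\dots,U_rf_r)=\tau_\bw(f_1,\dots,f_r)$. By Lemma~\ref{L:rigid}(iii), this means that $\Delta^i_\bw U_i=U_j^{(j)}\Delta^i_\bw$ on $V_{w_i}$.

Now fix $i$ and a typical $\bw^*$, and abbreviate $\Delta=\Delta^i_\bw$, $P=P^i_\bw$, $V=V_{w_i}$. Let $G$ be the group of unitaries $U$ of $V$ such that, for \emph{every} $j\ne i$, there is a unitary $U_j$ of $V_{w_j}$ with $\Delta U=U_j^{(j)}\Delta$ on $V$. We have shown that almost every $U$ over $w_i^*$ lies in $G$. Elements of $G$ commute with $P|_V$. So they preserve $V_0:=\overline{PV}$, on which $\Delta$ is injective.

Since $r\ge3$, there are distinct $j,k\ne i$. For $U,\tilde U\in G$ we get
\[
\Delta U\tilde U=U_j^{(j)}\tilde U_k^{(k)}\Delta=\Delta\tilde UU.
\]
So $G$ acts commutatively on $V_0$. Next let $f\in V$ and $j\ne i$, and let $\Pi$ be a finite rank projection of $V_{w_j}$. Using a position $k\ne i,j$, we see that
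\[
\norm{(1-\Pi^{(j)})\Delta Uf}=\norm{(1-\Pi^{(j)})\Delta f}\qquad(U\in G).
\]
The right side can be made arbitrarily small for each $j$. So $\{\Delta Uf:U\in G\}$ is precompact, and so is $\{UPf:U\in G\}=\{\Delta^*\Delta Uf:U\in G\}$. A commutative group of unitaries with precompact orbits has discrete spectrum. Hence $P^i_\bw V_{w_i}\subset L^2(\Gamma_{w_i^*})$.

Average over $\bw$ given $w_i^*$, using Lemma~\ref{L:basic}(i), and sum over $i$. We get $\bar P_wV_w\subset L^2(\Gamma_{w^*})$. The operator $\bar P_w$ is self-adjoint, preserves $V_w$ and is injective on it, so $\bar P_wV_w$ is dense in $V_w$. As $L^2(\Gamma_{w^*})$ is the $L^2$ space of a sub-$\sigma$-algebra of $\CB_w$, it equals $L^2(\CB_w)$.

\textbf{Step 4: conclusion.}
Functions in $L^2(\CB_w)$ are fixed by $M_\omega^*M_\omega$. So by Lemma~\ref{L:rigid}(iii), the spaces $L^2(\CB_w)$ have the property in (i). They have the property in (ii) because they contain a non-zero element of $H_w$ with integral $0$. Take a sated enlargement of $X\times_WW^*\to W^*$ and pull $\Gamma$ back to it. By (S2), the new operators $\Delta^i$ agree with the old ones on functions pulled back from $X$. So (i) and (ii) persist.
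\end{proof}

\subsection{Relations between characters}
From now on we assume that Theorem~\ref{T:key} fails, and we fix a pair and a bundle as in Proposition~\ref{P:characters}. Define
\[
R_\bw:=\Big\{(\rho_i)\in\prod_i\Gamma_{w_i}\colon \prod_i\rho_i(x_i)\text{ is $\lambda_\bw$-almost surely constant}\Big\}.
\]
These groups form an equivariant family. Let $D^i_\bw\subset\Gamma_{w_i}$ be the $i$-th projection of $R_\bw$. By Lemma~\ref{L:indep}, an element of $R_\bw$ with one zero coordinate is zero. So each projection $R_\bw\to D^i_\bw$ is an isomorphism.

Given sections $\gamma_1,\dots,\gamma_r$ of $\Gamma$, let $u_\bn(w)$ and $u(\bw)$ be the indicators of the events
\[
\sum_iT_*^{-n_i}\gamma_i(T^{n_i}w)=0\qquad\text{and}\qquad(\gamma_i(w_i))_i\in R_\bw .
\]
Call a function on $W^I$ \emph{elementary} if it is a finite sum of products of bounded functions of one coordinate.

\begin{lemma}[Relations are exact]\label{L:exact}
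Almost surely, $\tau_\bw$ vanishes on all tuples of characters outside $R_\bw$. Moreover, for every elementary $G$,
\begin{equation}\label{E:exact}
\lim_{N\to\infty}\E_{\bn\sim\nu_N}\int|u_\bn(w)-G(T^\bn w)|^2\,d\mu_W=\int|u-G|^2\,d\lambda_W .
\end{equation}
\end{lemma}

\begin{proof}
Represent $\gamma_i$ by $\chi_i\in L^\infty(\mu)$. On each fibre $\prod_iT^{n_i}\chi_i$ is a character. So for every $k\in\N$,
\[
u_\bn=\Big|\E\Big(\prod_iT^{n_i}\chi_i\,\Big|\,W\Big)\Big|^{2k}.
\]
Consider a limit joining of the $2k$-fold relative power of $X$ over $W$. Apply (S1) to each copy of $X$, with the other copies as the new base. It shows that the $2k$ samples from $X^I$ are independent given $\bw$. Therefore
\[
\lim_{N\to\infty}\E_{\bn\sim\nu_N}\int u_\bn(w)\,G(T^\bn w)\,d\mu_W=\int|\tau_\bw(\chi_1,\dots,\chi_r)|^{2k}\,G\,d\lambda_W.
\]
Comparing $k=1$ and $k=2$ gives $|\tau_\bw(\chi_1,\dots,\chi_r)|\in\{0,1\}$, so this modulus equals $u(\bw)$. Expanding the square and using $u_\bn^2=u_\bn$ gives \eqref{E:exact}.
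\end{proof}

By this lemma and Proposition~\ref{P:characters}, $R_\bw\ne0$ with positive probability. Also, for $\chi\in\Gamma_{w_i}$,
\begin{equation}\label{E:P}
P^i_\bw\chi=\chi\ \text{ if }\chi\in D^i_\bw,\qquad P^i_\bw\chi=0\ \text{ otherwise.}
\end{equation}

\section{From characters to unit equations -- concluding the proof of Theorem~\ref{T:key}}\label{S:algebra}

The groups $R_\bw$ identify parts of different fibres of $\Gamma$. We first find a sub-bundle on which these identifications are defined everywhere. We then use them to show that $T$ acts on this sub-bundle through a commutative group.

\subsection{A sub-bundle with a common domain}

\begin{proposition}\label{P:domain}
There are a non-trivial equivariant family of subgroups $\Gamma'_w\subset\Gamma_w$ and a measure $\lambda'\in\CJ(W)$ with $\lambda'\ll\lambda_W$, such that for $\lambda'$-almost every $\bw$ the group $R_\bw\cap\prod_i\Gamma'_{w_i}$ projects isomorphically onto each $\Gamma'_{w_i}$.
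\end{proposition}

\begin{proof}
Pass to a subsequence along which the law of $\lambda_W^\bn\in\CJ(W)$, for $\bn\sim\nu_N$, converges to a measure $\pi$ on $\CJ(W)$. Then $\lambda_W=\int p\,d\pi(p)$. Sample $p$ from $\pi$ and then $\bw$ from $p$. Each $w_i$ is independent of $p$. For $\gamma\in\Gamma_w$ put
\[
\theta^i_\gamma(p):=p(\gamma\in D^i_\bw\mid w_i=w),\qquad\theta_\gamma:=(\theta^i_\gamma)_{i\in I}\in L^1(\pi)^I .
\]
Equivariance gives $\theta_{T_*\gamma}=\theta_\gamma$.

\smallskip
\noindent\textbf{Claim.} \emph{There is a countable set of tuples of indicator functions such that, for $\lambda_W$-almost every $\bv$ and every $\rho\in R_\bv$, the tuples $\theta_{\rho_1},\dots,\theta_{\rho_r}$ are equal and belong to this set.}
\smallskip

Fix sections $\gamma,\gamma'$ and indices $i$ and $j\ne k$. Let $S$ be the set of $\bv$ for which some $\rho\in R_\bv$ has $\rho_j=\gamma(v^j)$ and $\rho_k=\gamma'(v^k)$. Let $F(\bw)$ and $F'(\bw)$ be the indicators of the events $\gamma(w_i)\in D^i_\bw$ and $\gamma'(w_i)\in D^i_\bw$. Choose elementary functions $G,G'$ within $\veps$ of $F,F'$ in $L^2(\lambda_W)$.

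Take the link of Lemma~\ref{L:column} for a typical component $\eta$. If $\omega$ lies over a point of $S$, then $M_\omega$ sends the character $\gamma(v^j)$ to a non-zero multiple of the conjugate of $\gamma'(v^k)$. By Lemma~\ref{L:rigid}(i) and \eqref{E:P}, we have $F(\bw)=F'(\bw')$ almost surely on the event that $\omega_i$ lies over $S$. This holds for every limit joining of the link. Hence
\[
\limsup_{N\to\infty}\E_{\bn\sim\nu_N}\int\mathbf 1_S(T^{n_i}\bv)\,\big|G(T^\bn v^j)-G'(T^\bn v^k)\big|^2\,d\eta\le4\veps^2 .
\]
By Fatou's lemma the same bound holds with $\lambda_W$ in place of $\eta$.

By Lemma~\ref{L:basic}(ii), the image of $\mathbf 1_S\lambda_W$ under $\bv\mapsto(v^j,v^k)$ has a bounded density $g$ with respect to $\mu_W\times\mu_W$. Both $\lambda_W$ and $\mu_W\times\mu_W$ are invariant. So the last integral, taken against $\lambda_W$, equals $\Psi(\lambda_W^\bn)$, where
\[
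\Psi(p):=\iint g(w_i,w_i')\,|G(\bw)-G'(\bw')|^2\,dp(\bw)\,dp(\bw').
\]
Approximating $g$ in $L^1$ by sums of products shows that $\Psi$ is continuous on $\CJ(W)$. Thus $\int\Psi\,d\pi\le4\veps^2$. Letting $\veps\to0$, we obtain
\[
\iiint g(w_i,w_i')\,|F(\bw)-F'(\bw')|^2\,dp(\bw)\,dp(\bw')\,d\pi(p)=0 .
\]

Condition on $p$ and on $(w_i,w_i')=(w,w')$, where $g(w,w')>0$. Then $F$ and $F'$ are independent and almost surely equal, so they are constant. Hence $\theta_{\gamma(w)}=\theta_{\gamma'(w')}$, and this is a tuple of indicators, for $\mu_W\times\mu_W$-almost every $(w,w')$ with $g(w,w')>0$. By Fubini's theorem, the common value is almost always one of the countably many atoms of the law of $\theta_{\gamma'(w')}$. These conclusions therefore hold at $(v^j,v^k)$ for almost every $\bv\in S$. Letting $\gamma,\gamma'$ run through countably many sections proves the Claim.

\smallskip
By the Claim there are sets $E_i\subset\CJ(W)$ such that, with positive probability, some non-zero $\rho\in R_\bw$ has $\theta_{\rho_j}=(\mathbf 1_{E_i})_{i\in I}$ for all $j$. On this event $\rho_i\in D^i_\bw$. Almost surely, an event that occurs has positive conditional probability given $(p,w_i)$. So on this event $\theta^i_{\rho_i}(p)>0$, that is, $p\in E_i$, for every $i$. Thus $E:=\bigcap_iE_i$ has $\pi(E)>0$. Put
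\[
\Gamma'_w:=\{\gamma\in\Gamma_w\colon\theta^i_\gamma=1\text{ a.e. on $E$, for all }i\},\qquad\lambda':=\frac1{\pi(E)}\int_Ep\,d\pi(p).
\]
The sets $\Gamma'_w$ are subgroups and form an equivariant family. They are non-trivial on a set of positive measure, hence almost everywhere. For $\lambda'$-almost every $\bw$ we have $\Gamma'_{w_i}\subset D^i_\bw$. By the Claim, if one coordinate of $\rho\in R_\bw$ lies in $\Gamma'$, then all do. The result follows.
\end{proof}

We now replace $\Gamma$ by $\Gamma'$ and $R_\bw$ by $R_\bw\cap\prod_i\Gamma'_{w_i}$. Lemma~\ref{L:exact} remains valid. For $\lambda'$-almost every $\bw$, the first two coordinates of $R_\bw$ form the graph of an isomorphism
\[
\beta_\bw\colon\Gamma_{w_1}\to\Gamma_{w_2},
\]
and this family is equivariant.

\subsection{A commutative cocycle}
Sets of isomorphisms between countable groups are given the Polish topology of pointwise convergence.

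\begin{lemma}\label{L:central}
Let $\Omega\to W$ be an ergodic extension and let $\phi_\omega\in\Aut(\Gamma_w)$ be an equivariant family. Then $\phi_\omega=\phi_w$ depends only on $w$, and $\beta_\bw\phi_{w_1}=\phi_{w_2}\beta_\bw$ for $\lambda'$-almost every $\bw$.
\end{lemma}

\begin{proof}
Let $(\gamma_i)$ and $(\gamma'_i)$ be two tuples of sections, with indicators $u_\bn,u$ and $u'_\bn,u'$ as in Lemma~\ref{L:exact}. Let $S_i:=\{\omega\colon\phi_\omega\gamma_i(w)=\gamma_i'(w)\}$. If $T^{n_i}\omega\in S_i$ for all $i$, then equivariance gives $u_\bn(w)=u'_\bn(w)$. Approximate $u$ and $u'$ by elementary functions and use \eqref{E:exact}. We get $u(\bw)=u'(\bw)$ for $\lambda_\Omega$-almost every $\bom\in\prod_iS_i$. Thus $(\phi_{\omega_i})_{i}$ preserves $R_\bw$ almost surely.

Consequently $\beta_\bw\phi_{\omega_1}=\phi_{\omega_2}\beta_\bw$ almost surely on the set where $d\lambda'/d\lambda_W>0$. By (S3), the two sides are independent given $\bw$. So $\phi_{\omega_1}$ is constant given $\bw$. Given $\bw$, the point $\omega_1$ has the law of $\omega$ given $w_1$, and $w_1$ has law $\mu_W$ under $\lambda'$. Hence $\phi_\omega$ depends only on $w$.
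\end{proof}

\begin{proposition}\label{P:cocycle}
There are a countable group $\Gamma_0$, isomorphisms $\iota_w\colon\Gamma_0\to\Gamma_w$, and an abelian subgroup $C\subset\Aut(\Gamma_0)$ with the following properties. The cocycle $A_n(w):=\iota_{T^nw}^{-1}T_*^n\iota_w$ takes values in $C$. Moreover, there are an extension $\Xi$ of the system $W\times W$ and a map $\kappa\colon\Xi\to C$ such that, for $\xi$ over $(w,w')$,
\begin{equation}\label{E:kappa}
A_n(w')\kappa(\xi)=\kappa(T^n\xi)A_n(w)\qquad(n\in\Z).
\end{equation}
\end{proposition}

\begin{proof}
Sample $\bw$ from $\lambda'$ and, independently, an integer $m$ from a law of full support. Put
\[
\xi=(w,w',\Phi):=(w_1,\ T^mw_2,\ T_*^m\beta_\bw).
\]
The law of $\xi$ is invariant under $T\xi:=(Tw,Tw',T_*\Phi T_*^{-1})$. By Lemma~\ref{L:basic}(ii), $(w,w')$ has a $T\times T$-invariant density with respect to $\mu_W\times\mu_W$. The set where it is positive is also invariant under $\mathrm{id}\times T$, so it has full measure. Dividing by this density, we obtain a system $\Xi$ that extends $W\times W$.

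Let $\PP_{w,w'}$ be the law of the isomorphism $\Phi\colon\Gamma_w\to\Gamma_{w'}$ given $(w,w')$. Any $\phi$ as in Lemma~\ref{L:central} satisfies
\begin{equation}\label{E:parallel}
\Phi\phi_w=\phi_{w'}\Phi\qquad\text{for a.e. $(w,w')$ and all $\Phi$ in the support of }\PP_{w,w'},
\end{equation}
because the identity holds almost surely and is a closed condition on $\Phi$.

Now take $w_0,w,w'$ independent, and then $\Phi_1,\Phi_2,\Phi_3$ conditionally independent with laws $\PP_{w_0,w}$, $\PP_{w,w'}$, $\PP_{w_0,w'}$. This defines a system that extends $W$ through $w_0$. On it,
\[
\phi:=\Phi_3^{-1}\Phi_2\Phi_1\in\Aut(\Gamma_{w_0})
\]
is an equivariant family. Let $\zeta$ denote the ergodic component of this system. It is independent of $w_0$, since $W$ is ergodic. By Lemma~\ref{L:central} on each component, $\phi=\phi^\zeta_{w_0}$, where for almost every $\zeta$ the family $\phi^\zeta$ over $W$ is equivariant and satisfies \eqref{E:parallel}.

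Fix a typical $w_0$ and put $\Gamma_0:=\Gamma_{w_0}$. Choose $\iota_w$ measurably in the support of $\PP_{w_0,w}$. Define $\kappa(\xi):=\iota_{w'}^{-1}\Phi\iota_w$; then \eqref{E:kappa} holds by construction. Let $\Lambda\subset\Aut(\Gamma_0)$ be the closed group generated by the support of the law of $\phi$ given $w_0$, which is the law of $\phi^\zeta_{w_0}$. For almost every $(w,w')$ we have $\Phi_3^{-1}\Phi_2\Phi_1\in\Lambda$ almost surely, and hence for all choices in the three supports. So $\kappa\in\Lambda$ almost surely.

By \eqref{E:parallel} and Fubini's theorem, $\iota_w^{-1}\phi^\zeta_w\iota_w=\phi^\zeta_{w_0}$ for almost every $(\zeta,w)$. Equivariance and \eqref{E:parallel} then show that $\phi^\zeta_{w_0}$ almost surely commutes with $A_1(w)$ and with $\kappa(\xi)$. So almost every $A_1(w)$ and $\kappa(\xi)$ centralizes $\Lambda$. In particular $\kappa$ takes values in the centre $Z(\Lambda)$. By \eqref{E:kappa}, almost all $A_1(w)$ lie in a single coset $AZ(\Lambda)$, where $A$ centralizes $\Lambda$. Let $C$ be generated by $A$ and $Z(\Lambda)$.
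\end{proof}

\subsection{An equation in a field}

\begin{lemma}\label{L:field}
Let $\K$ be a finitely generated field, and let $c\colon\Z\to\K^\times$ be such that the ratios $c_{n+m}/(c_nc_m)$ take finitely many values. Suppose that
\[
\limsup_{N\to\infty}\nu_N\Big\{\bn\colon\sum_{i\in I}b_ic_{n_i}=0\Big\}>0
\]
for some $b_i\in\K$ that are not all zero. Then $c$ takes finitely many values.
\end{lemma}

\begin{proof}
Among all such relations choose one whose support $J=\{i\colon b_i\ne0\}$ is minimal. Then $|J|\ge2$. Pass to a subsequence along which its probability tends to $\delta>0$. Every fixed non-trivial relation supported on a proper subset of $J$ has probability $o(1)$. Fix $j\in J$ and put $x_i:=b_ic_{n_i}/(b_jc_{n_j})$. The relation reads $\sum_{i\in J}x_i=0$, with $x_j=1$.

All $c_n$ lie in the group generated by $c_1$ and the ratios in the hypothesis. So they lie, together with the $b_i$ for $i\in J$, in a finitely generated group $C'\subset\K^\times$. In positive characteristic we enlarge $C'$ so that it contains all roots in $\K$ of its elements.

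Suppose first that $\K$ has characteristic $0$. Vanishing proper subsums have probability $o(1)$. By Theorem~\ref{T:ESS}, the tuple $(x_i)$ lies in a fixed finite set with probability at least $\delta-o(1)$.

Suppose next that $\K$ has characteristic $p>0$. We claim that for each $k\ge0$, with probability $\delta-o(1)$ the relation holds and every $x_i$ is a $p^k$-th power in $C'$. This is clear for $k=0$. Assume it for $k$, put $q=p^k$, and write $x_i=y_i^q$. Then $\sum_{i\in J}y_i=0$ and $y_j=1$. Apply a derivation $D$ and raise to the power $q$. This gives
\[
\sum_{i\in J\setminus\{j\}}(Dy_i/y_i)^q\,x_i=0 .
\]
The map $y\mapsto Dy/y$ is a homomorphism on $C'$ that kills $p$-th powers, so it has finite range. Hence the last equation is one of finitely many fixed relations on $J\setminus\{j\}$. By minimality, all $Dy_i$ vanish outside an event of probability $o(1)$. Using finitely many derivations we get $y_i\in\K^p$, and so $y_i$ is a $p$-th power in $C'$. This proves the claim.

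Assume now that $c$ takes infinitely many values. Then some homomorphism $\psi\colon C'\to\Z$ is unbounded on $\{c_n\}$. The map $n\mapsto\psi(c_n)$ is additive up to a bounded error, so $\psi(c_n)=vn+O(1)$ for a real $v\ne0$. Fix $i\in J\setminus\{j\}$. Then $\psi(x_i)=v(n_i-n_j)+O(1)$.

In both characteristics, the following holds for arbitrarily large $q$. With probability at least $\delta-o(1)$, the number $s:=v(n_i-n_j)/q$ is within $O(1/q)$ of an integer, where the implied constant does not depend on $q$. Fix $L>2/\delta$ and take $q$ large. Then $|\E_{h\in[L]}\,e(hs)|^2\ge1/2$ on this event. On the other hand, $hv/q\notin\Theta$ for $0<|h|<L$. So the $\nu_N$-average of $|\E_{h\in[L]}\,e(hs)|^2$ tends to $1/L<\delta/2$, a contradiction.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:key}}
Identify each $\Gamma_w$ with $\Gamma_0$ through $\iota_w$, and put $B_n(w):=A_n(w)^{-1}$. Since $\Gamma_0$ is countable, there are non-zero $\gamma_1,\dots,\gamma_r\in\Gamma_0$ such that $(\gamma_i)\in R_\bw$ with probability $\delta>0$. By \eqref{E:exact} with $G=0$,
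\begin{equation}\label{E:positive}
\lim_{N\to\infty}\E_{\bn\sim\nu_N}\,\mu_W\Big\{w\colon\sum_iB_{n_i}(w)\gamma_i=0\Big\}=\delta .
\end{equation}
Replace $\Gamma_0$ by the subgroup generated by the $C$-orbits of the $\gamma_i$, and $C$ by its image acting on this subgroup. As $C$ is abelian, its elements are now determined by their values on the $\gamma_i$. So $C$ is countable.

By \eqref{E:kappa}, $B_n(w')B_n(w)^{-1}=\kappa(\xi)\kappa(T^n\xi)^{-1}$. Hence for each $\veps>0$ there is a finite $S_\veps\subset C$ such that
\[
(\mu_W\times\mu_W)\{B_n(w')\notin B_n(w)S_\veps\}<\veps\qquad\text{for all }n .
\]
Put $S:=S_{1/4}$. By Fubini's theorem we can choose $c_n\in C$ with $\mu_W\{B_n\in c_nS\}>3/4$. Since $w$ and $w'$ are independent, it follows that
\begin{equation}\label{E:tight}
\mu_W\{B_n\notin c_nSS_\veps\}<2\veps\qquad\text{for all }n .
\end{equation}
We have $B_{n+m}(w)=B_m(w)B_n(T^mw)$, and three events of measure greater than $3/4$ intersect. So $c_{n+m}\in c_nc_mSSS^{-1}$. In particular, all $c_n$ lie in a finitely generated subgroup $C_0\subset C$.

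Combine \eqref{E:positive} with \eqref{E:tight} for $\veps=\delta/(4r)$, and use the pigeonhole principle. We find non-zero $b_1,\dots,b_r\in\Gamma_0$ such that
\[
\limsup_{N\to\infty}\nu_N\Big\{\bn\colon\sum_ic_{n_i}b_i=0\Big\}>0 .
\]
Let $\CM\subset\Gamma_0$ be the module generated by the $b_i$ over the Noetherian ring $\Z[C_0]$. It has an associated prime $\mathfrak p$, that is, a prime which is the annihilator of some non-zero $b\in\CM$. Let $\K$ be the fraction field of $\Z[C_0]/\mathfrak p$. By Nakayama's lemma $\CM\otimes_{\Z[C_0]}\K\ne0$. A non-zero $\K$-linear functional on this space turns our relation into one of the kind in Lemma~\ref{L:field}. Hence the $c_n$ take finitely many values modulo $\mathfrak p$, and the set $\{c_nb\colon n\in\Z\}$ is finite.

So there is a finite set $F\subset\Gamma_0$ with $\mu_W\{w\colon B_n(w)b\in F\}>3/4$ for all $n$. For $\gamma\in\Gamma_0$, let $\chi_\gamma\in L^\infty(\mu)$ represent the section $w\mapsto\iota_w\gamma$. Then
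\[
\sum_{\gamma\in F}\norm{\E\big(T^n\chi_b\cdot\overline{\chi_\gamma}\mid W\big)}_{L^2}^2>\frac34\qquad\text{for all }n\in\Z.
\]
But $\E(\chi_b|W)=0$ and $X\times_WX$ is ergodic. By the mean ergodic theorem for $\chi_b\otimes\overline{\chi_b}$, the Ces\`aro averages of the left side tend to $0$. This contradiction completes the induction, and proves Theorems~\ref{T:key} and~\ref{T:distal}. \qed

\section{Proof of Theorems~\ref{T:AP} and~\ref{T:JE}}

It remains to pass through the distal part of the system.

\begin{proposition}\label{P:lift}
Let $(\nu_N)$ be pairwise equidistributed on $\Z^I$, let $X$ be ergodic with a limit joining $\lambda_X$, and let $Z$ be a factor of $X$. Define $\sigma\in\CJ(X)$ by
\[
\int\bigotimes_if_i\,d\sigma:=\int\bigotimes_i\E(f_i|Z)\,d\lambda_Z .
\]
If every invariant function of $(X^I,\sigma)$ is $Z^I$-measurable, then $\lambda_X=\sigma$.
\end{proposition}

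\begin{proof}
For a factor $Y$ between $X$ and $Z$, let $\sigma_Y$ be the projection of $\sigma$. We show that $\lambda_Y=\sigma_Y$ along a tower given by (W3) for $X\to Z$. This holds for $Y=Z$ and passes to inverse limits.

Suppose that it holds for $Y$, and let $Y'=Y\times G/H$ be an isometric extension of $Y$ inside $X$. Then $\sigma_{Y'}$ is the product of $\sigma_Y$ with the Haar measure of $(G/H)^I$. Let $\mathcal V$ be a finite dimensional $G^I$-invariant space of continuous functions on $(G/H)^I$ that contains the constants. Consider $F=\phi\otimes u$, with $\phi$ bounded on $Y^I$ and $u\in\mathcal V$. By the Peter--Weyl theorem, such functions determine a measure.

The averages $F_K:=\E_{k\in[K]}T^kF$ converge in $L^2(\sigma_{Y'})$ to an invariant function $F_\infty$. By hypothesis, $F_\infty$ is a function on $Y^I$. On each fibre $F_K-F_\infty$ lies in $\mathcal V$, where the uniform and $L^2$ norms are equivalent. Since $\lambda_{Y'}$ also projects to $\sigma_Y$, we get $F_K\to F_\infty$ in $L^2(\lambda_{Y'})$. By invariance,
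\[
\int F\,d\lambda_{Y'}=\int F_\infty\,d\sigma_Y=\int F\,d\sigma_{Y'} .
\]
So $\lambda_{Y'}=\sigma_{Y'}$.

We thus reach a factor $W$ with $\lambda_W=\sigma_W$ and $X\to W$ rwm. By Theorem~\ref{T:key}, $\lambda_X$ is relatively independent over $\lambda_W$. So is $\sigma$, and hence $\lambda_X=\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:AP}}
The implication (i)$\implies$(ii) is trivial, and (ii)$\iff$(iii) is part of Theorem~\ref{T:FK}. Assume (iii). By ergodic decomposition we may assume that the system is ergodic. After merging terms, we may assume that the $k_i$ are distinct and non-zero. The sequences $k_1a,\dots,k_\ell a$ are then pairwise equidistributed. Let $\nu_N$ be the law of \eqref{E:doubled} for these sequences, with $I=[2\ell]$, and put $Z:=Z_{\ell+1}$.

Define $\sigma\in\CJ(X)$ by
\[
\int\bigotimes_{i\in I}f_i\,d\sigma:=\int L(f_1,\dots,f_\ell)\,L(f_{\ell+1},\dots,f_{2\ell})\,d\mu .
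\]
By Theorem~\ref{T:FK} and approximation by nilsystems, \eqref{E:AP} converges in $L^2(\mu)$ to $L(f_1,\dots,f_\ell)$ whenever all $f_i$ are $Z$-measurable. So every limit joining satisfies $\lambda_Z=\sigma_Z$. By \eqref{E:HK}, $\sigma$ is the relatively independent extension of $\sigma_Z$.

Let $F=\bigotimes_if_i$, where the $f_i$ are $1$-bounded and $\E(f_j|Z)=0$ for some $j$. By \eqref{E:HK} and H\"older's inequality, the projection of $F$ on the invariant functions of $\sigma$ has squared norm
\[
\lim_{H\to\infty}\E_{h\in[H]}\int\overline F\cdot T^hF\,d\sigma\le C\limsup_{H\to\infty}\E_{h\in[H]}\nnorm{\overline{f_j}\cdot T^hf_j}_{\ell+1}\le C\nnorm{f_j}_{\ell+2}^2=0 .
\]
Such $F$ span the orthogonal complement of the $Z^I$-measurable functions. So all invariant functions of $\sigma$ are $Z^I$-measurable, and Proposition~\ref{P:lift} shows that every limit joining equals $\sigma$.

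Take $f_{\ell+i}=\overline{f_i}$. Then the squared norm of \eqref{E:AP} tends to $\norm{L(f_1,\dots,f_\ell)}_2^2$, which is $0$ if some $\E(f_j|Z)=0$. We have already treated $Z$-measurable functions, so (i) follows by multilinearity. \qed

\subsection{Proof of Theorem~\ref{T:JE}}
Jointly ergodic sequences are good for equidistribution, as one sees by testing on characters of ergodic rotations. Conversely, suppose that $a_1,\dots,a_\ell$ are good for equidistribution, and let $X$ be ergodic with Kronecker factor $Z$. The laws of \eqref{E:doubled} are pairwise equidistributed, with $\Theta=\{0\}$.

For eigenfunctions, \eqref{E:general} converges in $L^2(\mu)$ to the product of the integrals. So every limit joining $\lambda_Z$ is the product measure, and the measure $\sigma$ of Proposition~\ref{P:lift} is $\mu^{\otimes2\ell}$. The invariant functions of a product system are measurable with respect to the product of the Kronecker factors. Hence every limit joining of $X$ is the product measure. It follows that \eqref{E:general} tends to $0$ in $L^2(\mu)$ when some $f_j$ has integral $0$. Multilinearity completes the proof. \qed

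\begin{thebibliography}{99}

\bibitem{Al25} R.~Alweiss. New obstacles to multiple recurrence. Preprint (2025).

\bibitem{Au10} T.~Austin. On the norm convergence of non-conventional ergodic averages. \emph{Ergodic Theory Dynam. Systems} \textbf{30} (2010).

\bibitem{Au15} T.~Austin. Pleasant extensions retaining algebraic structure, I. \emph{J. Anal. Math.} \textbf{125} (2015).

\bibitem{BG22} J.~Bri\"et, B.~Green. Multiple correlation sequences not approximable by nilsequences. \emph{Ergodic Theory Dynam. Systems} \textbf{42} (2022).

\bibitem{dJR87} A.~del Junco, D.~Rudolph. On ergodic actions whose self-joinings are graphs. \emph{Ergodic Theory Dynam. Systems} \textbf{7} (1987).

\bibitem{ESS02} J.-H.~Evertse, H.~P.~Schlickewei, W.~M.~Schmidt. Linear equations in variables which lie in a multiplicative group. \emph{Ann. of Math.} \textbf{155} (2002).

\bibitem{Fr23} N.~Frantzikinakis. Joint ergodicity of sequences. \emph{Adv. Math.} \textbf{417} (2023); arXiv:2102.09967.

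\bibitem{FJLW10} N.~Frantzikinakis, M.~Johnson, E.~Lesigne, M.~Wierdl. Powers of sequences and convergence of ergodic averages. \emph{Ergodic Theory Dynam. Systems} \textbf{30} (2010).

\bibitem{FK24} N.~Frantzikinakis, B.~Kuca. Degree lowering for ergodic averages along arithmetic progressions. \emph{J. Anal. Math.} \textbf{154} (2024).

\bibitem{FLW09} N.~Frantzikinakis, E.~Lesigne, M.~Wierdl. Powers of sequences and recurrence. \emph{Proc. Lond. Math. Soc.} \textbf{98} (2009).

\bibitem{Fu61} H.~Furstenberg. Strict ergodicity and transformation of the torus. \emph{Amer. J. Math.} \textbf{83} (1961).

\bibitem{Fu77} H.~Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Anal. Math.} \textbf{31} (1977).

\bibitem{Gl03} E.~Glasner. \emph{Ergodic theory via joinings}. Amer. Math. Soc., 2003.

\bibitem{Gr26} B.~Green. On Alweiss's example for multiple recurrence. arXiv:2607.24594.

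\bibitem{Ho91} B.~Host. Mixing of all orders and pairwise independent joinings of systems with singular spectrum. \emph{Israel J. Math.} \textbf{76} (1991).

\bibitem{HK05} B.~Host, B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} \textbf{161} (2005).

\bibitem{Lei05} A.~Leibman. Convergence of multiple ergodic averages along polynomials of several variables. \emph{Israel J. Math.} \textbf{146} (2005).

\bibitem{Ma04} D.~Masser. Mixing and linear equations over groups in positive characteristic. \emph{Israel J. Math.} \textbf{142} (2004).

\bibitem{MS80} C.~Moore, K.~Schmidt. Coboundaries and homomorphisms for non-singular actions and a problem of H.~Helson. \emph{Proc. Lond. Math. Soc.} \textbf{40} (1980).

\bibitem{O26a} OpenAI. Rokhlin's multiple-mixing problem for one transformation. Preprint (2026), \texttt{github.com/openai/math}.

\bibitem{O26b} OpenAI. Pointwise multiple ergodic averages for mixing transformations. Preprint (2026), \texttt{github.com/openai/math}.

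\bibitem{Pe19} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.} \textbf{168} (2019).

\bibitem{PP24} S.~Peluse, S.~Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} \textbf{238} (2024).

\bibitem{SW93} K.~Schmidt, T.~Ward. Mixing automorphisms of compact groups and a theorem of Schlickewei. \emph{Invent. Math.} \textbf{111} (1993).

\bibitem{Sh26a} O.~Shalom. Non-vanishing of multiple correlation sequences. arXiv:2607.13286.

\bibitem{Sh26b} O.~Shalom. A structure theorem for multiple correlation sequences on nilsystems. arXiv:2610.33596.

\bibitem{Zie07} T.~Ziegler. Universal characteristic factors and Furstenberg averages. \emph{J. Amer. Math. Soc.} \textbf{20} (2007).

\bibitem{Zim76} R.~Zimmer. Ergodic actions with generalized discrete spectrum. \emph{Illinois J. Math.} \textbf{20} (1976).

\end{thebibliography}

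\end{document}
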